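\documentclass[letterpaper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\newtheorem*{genintro}{Theorem \ref{generators}}
\newtheorem*{morintro}{Theorem \ref{morita}}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{assumption}{Assumption}
\newtheorem{example}[thm]{Example}

\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\rk}{rk}

\title{Simple noetherian rings: two generators and Morita equivalence to a domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
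We study modules over a simple right noetherian ring with infinite center and finite Krull dimension. We begin by realizing the cokernels of a pencil of module maps as the fibers of a single module on which a polynomial ring acts, as it does on graded modules over a classical generalized Weyl algebra. Then we use this action to show that every finitely generated torsion module is cyclic. Next, we prove that the ring has stable rank at most two, and that it is Morita equivalent to a domain if its global dimension is finite. Finally, we compute the minimal number of generators of every finitely generated module. In particular, every right ideal is generated by two elements.
\end{abstract}

\maketitle

\section{Introduction}

The basic numerical invariant of a module over a simple noetherian ring is its rank.

\begin{defn}[Rank]
Let $A$ be a simple right noetherian ring, with simple artinian ring of fractions $\operatorname{Frac}(A)$. The \emph{reduced rank} $\rho(M)$ of a finitely generated right module $M$ is the length of $M \otimes_A \operatorname{Frac}(A)$. The \emph{rank} of $M$ is $\rk(M) = \rho(M)/\rho(A)$.
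\end{defn}

All modules are right modules, and all maps between them are module homomorphisms. We write $\Kdim M$ for the Krull dimension in the sense of Gabriel and Rentschler, so that the zero module has dimension $-1$ and nonzero artinian modules have dimension $0$. A module is \emph{torsion} if the annihilator of each of its elements is an essential right ideal. For these notions we refer to \cite[Chapters 7, 11 and 15]{GW}. Our main results concern the following class of rings.

\begin{assumption}
($\ast$) The ring $A$ is simple and right noetherian, its center is infinite, and $\Kdim A_A$ is finite.
\end{assumption}

The condition on the center is automatic in characteristic zero. Thus ($\ast$) holds for the ring $D(X)$ of differential operators on a smooth irreducible complex affine variety, for the simple factors of enveloping algebras of finite dimensional complex Lie algebras, and for simple generalized Weyl algebras (GWAs) over finitely generated commutative $\C$ algebras.

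A long-standing problem \cite[Appendix, Question 19]{GW} asks whether every right ideal of a simple noetherian ring is generated by two elements. The best general bound that we know is due to Stafford \cite{St1}: if $\Kdim A = n$, then $n+1$ elements suffice. His splitting and cancellation theorems \cite{St2} also have bounds that grow with $n$. In \cite{St3} he obtained two generators for the Weyl algebras in characteristic zero, and conjectured that their finitely generated torsion modules are cyclic. (A proof of that conjecture by other methods may have been announced recently. We have no reference, and claim no priority for the Weyl algebras.) His argument relies on coordinates. It extends to certain other rings of differential operators, see \cite{QR}, and Coutinho and Holland \cite{CH} obtained three generators for $D(X)$. Bell and Rogalski \cite{BR} proposed a family of $\Z$ graded rings generalizing the simple GWAs as a testing ground for the problem. Our main result answers the question for every ring satisfying ($\ast$).

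\begin{genintro}
Assume $(\ast)$. A finitely generated module $M$ is either free, or its minimal number of generators is exactly $\lfloor \rk(M) \rfloor + 1$. In particular, every finitely generated torsion module is cyclic and every right ideal is generated by two elements.
\end{genintro}

The same method applies to a second problem. A simple noetherian ring need not be Morita equivalent to a domain \cite{St4}, and the question is whether it must be when its global dimension is finite. Faith and Michler proved this for global dimension at most two, see \cite{CF}, and Stafford \cite{St5} proved it for Krull dimension one.

\begin{morintro}
Assume $(\ast)$. Then $A$ is Morita equivalent to a domain if and only if $\rho:K_0(A) \to \Z$ is surjective. This is the case if $A$ has finite right global dimension.
\end{morintro}

Both problems are usually posed for all simple noetherian rings. We do not settle them when the center is finite or when the Krull dimension exceeds the first infinite ordinal.

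The approach resembles Shipman's treatment of GWAs \cite{Sh}. A graded module over a classical GWA carries a second action of $\C[h]$, by module endomorphisms. It can therefore be cut into smaller fibers over the points of a line. Shipman constructs his Morita equivalences by moving the roots of the defining polynomial one at a time, and a move is allowed when it misses the finitely many other roots. Our way of working is similar, although our proofs do not depend on his theorems. An arbitrary simple ring offers neither a grading nor an element $h$. However, in section 2 we show that a pencil of maps into a module $M$ produces an action of $h$ on a quotient of $M$, and that this quotient sees all the cokernels in the pencil. Moving a map along the pencil to a point that is not a root lowers the Krull dimension of its cokernel.

In section 3 we use simplicity to find as many pencils as we like, arranged so that a later move does not undo an earlier one. This proves that torsion modules are cyclic. The device of passing to the annihilator of the elements already chosen comes from the finite length case, which goes back to Eisenbud and Robson \cite{ER}; see also \cite{St1}.

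Finally, in section 4 we show that a projective module maps onto every module of smaller rank. The two theorems above follow, together with splitting, cancellation and stable rank bounds that are independent of the Krull dimension.

\section{Modules over the line}

In this section and the next, $k$ is an infinite field and $A$ is an arbitrary $k$ algebra. We will view an $A$ module $M$ with an endomorphism $h$ as a $(k[h],A)$ bimodule.

\begin{defn}
Let $h \in \End_A(M)$ and $c \in k$. The \emph{fiber} of $M$ at $c$ is the $A$ module $M^c = M/(h-c)M$. We call $c$ a \emph{root} of $M$ if $h-c$ is not injective.
\end{defn}

\begin{lemma}\label{fibers}
Let $M$ be a nonzero noetherian module with an endomorphism $h$.
\begin{enumerate}
\item[(i)] $M$ has only finitely many roots.
\item[(ii)] If $c$ is not a root then $\Kdim M^c < \Kdim M$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The eigenspaces $\ker(h-c)$ are submodules and their sum is direct. As $M$ is noetherian, only finitely many of them are nonzero.

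(ii) Since $h-c$ is injective, every factor in the chain $M \supset (h-c)M \supset (h-c)^2M \supset \dotsb$ is isomorphic to $M^c$. By the definition of Krull dimension, all but finitely many factors in a descending chain of submodules of $M$ have dimension less than $\Kdim M$.
\end{proof}

\begin{example}
Let $A$ be a classical GWA with nonzero defining polynomial, and let $h \in \C[h] \subset A$ act on $M = A$ by left multiplication. Up to an exchange of left and right, the fibers are the modules $A^\lambda$ of \cite[\S 2]{Sh}. They are artinian by \cite[Lemma 2.1]{Sh}, although $A$ is not.
\end{example}

A general module may have no endomorphisms besides the scalars. The following notion is our substitute.

\begin{defn}
A \emph{pencil} is a pair of maps $f,g:J \to M$ with $g$ surjective.
\end{defn}

The chain of submodules in the next proof is known in the theory of matrix pencils as a Wong sequence \cite{Wo}.

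\begin{lemma}\label{pencil}
Let $f,g:J \to M$ be a pencil.
\begin{enumerate}
\item[(i)] There are a quotient $\bar{M}$ of $M$ and an endomorphism $h$ of $\bar{M}$ such that $\coker(f-cg) \cong \bar{M}^c$ for every $c \in k$.
\item[(ii)] Suppose that $M$ is noetherian and $\Kdim M \leq n$, where $n \geq 0$ is an integer. Then $\Kdim \coker(f-cg) \leq n-1$ for all but finitely many $c \in k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Define submodules of $M$ by $N_0 = 0$ and $N_{i+1} = f(g^{-1}(N_i))$. By induction $N_i \subset N_{i+1}$, so $N = \bigcup_i N_i$ is a submodule, and $f(g^{-1}(N)) \subset N$. Put $\bar{M} = M/N$ and let $\bar{f},\bar{g}:J \to \bar{M}$ be the induced maps. The map $\bar{g}$ is surjective and $\bar{f}$ vanishes on its kernel $g^{-1}(N)$. Hence $\bar{f} = h\bar{g}$ for an endomorphism $h$ of $\bar{M}$.

Fix $c \in k$. We claim that $N_i \subset (f-cg)(J)$ for all $i$. This is clear for $i=0$. If it holds for $i$ and $x \in g^{-1}(N_i)$, then
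\[
f(x) = (f-cg)(x) + c\,g(x) \in (f-cg)(J) + N_i = (f-cg)(J),
\]
so it holds for $i+1$. Thus $N$ lies in the image of $f-cg$, and
\[
\coker(f-cg) \cong \bar{M}/(\bar{f}-c\bar{g})(J) = \bar{M}/(h-c)\bar{g}(J) = \bar{M}^c.
\]

(ii) If $\bar{M} = 0$ then all the cokernels vanish. Otherwise apply Lemma \ref{fibers} to $\bar{M}$, which has dimension at most $n$.
\end{proof}

We now make several moves in succession.

\begin{prop}\label{moving}
Let $M$ be a noetherian module with $\Kdim M < d$, where $d$ is a positive integer. Let $J = J_0 \supset J_1 \supset \dotsb \supset J_d$ be a chain of modules, and let $f,g_1,\dotsc,g_d:J \to M$ be maps such that
\begin{equation}\label{triangular}
g_i(J_i) = 0 \quad \text{and} \quad f(J_d) + g_i(J_{i-1}) = M \qquad (1 \leq i \leq d).
\end{equation}
Then $f - \sum_{i=1}^d c_i g_i$ is surjective for some $c_1,\dotsc,c_d \in k$.
\end{prop}
\begin{proof}
We choose the scalars in the order $c_d,\dotsc,c_1$. Write $f_i = f - \sum_{j>i} c_j g_j$ and $L_i = f_i(J_i)$. We will arrange that
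\begin{equation}\label{invariant}
f(J_d) \subset L_i \quad \text{and} \quad \Kdim M/L_i \leq i-1.
\end{equation}
This holds for $i=d$. Suppose that it holds for some $i \geq 1$. By \eqref{triangular} and \eqref{invariant} we have $L_i + g_i(J_{i-1}) = M$, so $f_i$ and $g_i$ induce a pencil $J_{i-1} \to M/L_i$. Since $k$ is infinite, Lemma \ref{pencil} provides $c_i \in k$ such that $f_{i-1} = f_i - c_i g_i$ satisfies
\[
\Kdim M/\bigl(L_i + f_{i-1}(J_{i-1})\bigr) \leq i-2.
\]
Because $g_i(J_i) = 0$, we have $L_i = f_{i-1}(J_i) \subset f_{i-1}(J_{i-1}) = L_{i-1}$. Therefore \eqref{invariant} holds for $i-1$. When we reach $i=0$ it says that $f_0(J) = M$.
\end{proof}

\section{Torsion modules}

To apply Proposition \ref{moving} we need a supply of maps $g_i$. These will come from a faithfulness condition, taken from \cite{St1}.

\begin{defn}
A module is \emph{completely faithful} if each of its nonzero subquotients is faithful.
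\end{defn}

Over a simple ring every module is completely faithful. Note that quotients of torsion modules are torsion and quotients of completely faithful modules are completely faithful.

\begin{lemma}\label{supply}
Let $M$ be a nonzero, noetherian, completely faithful torsion module, let $I$ be a nonzero right ideal, and let $d \geq 1$. There are $w_1,\dotsc,w_d \in M$ such that, if we set $I_0 = I$ and $I_i = I_{i-1} \cap \ann(w_i)$, then
\[
I_d \neq 0 \quad \text{and} \quad \bigcap_{i=1}^d w_i I_{i-1} \neq 0.
\]
\end{lemma}
\begin{proof}
Being nonzero and noetherian, $M$ has a uniform submodule $U$. Suppose that $I_{i-1}$ has been defined and is nonzero. As $U$ is faithful, there is $w_i \in U$ with $w_i I_{i-1} \neq 0$. As $\ann(w_i)$ is essential, $I_i \neq 0$, and we can continue. The $w_i I_{i-1}$ are finitely many nonzero submodules of the uniform module $U$, so their intersection is nonzero.
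\end{proof}

Given a map $\phi:J \to A$ and an element $m \in M$, we write $m\phi:J \to M$ for the map $x \mapsto m\phi(x)$.

\begin{thm}\label{torsion}
Let $M$ be a noetherian, completely faithful torsion module of finite Krull dimension. For every module $J$, every map $f:J \to M$ and every nonzero map $\phi:J \to A$, there is an $m \in M$ such that $f + m\phi$ is surjective.
\end{thm}
\begin{proof}
The hypotheses pass to quotients of $M$. By noetherian induction we may assume that $M \neq 0$ and that the theorem holds, for all choices of $J$, $f$ and $\phi$, for every quotient of $M$ by a nonzero submodule.

Apply Lemma \ref{supply} with $I = \phi(J)$ and $d = \Kdim M + 1$, and put $N = \bigcap_i w_i I_{i-1}$. Set $J_i = \phi^{-1}(I_i)$ and $g_i = w_i\phi$. Then $J_0 = J$, and $\phi(J_i) = I_i$ because $I_i \subset \phi(J)$. Hence
\[
g_i(J_i) = w_i I_i = 0, \qquad g_i(J_{i-1}) = w_i I_{i-1} \supset N.
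\]
Now $N \neq 0$, and the restriction of $\phi$ to $J_d$ is nonzero since $I_d \neq 0$. So we may apply the theorem to $M/N$, with $J_d$ in place of $J$. We obtain $m' \in M$ such that the map $f' = f + m'\phi:J \to M$ satisfies $f'(J_d) + N = M$. Thus $f',g_1,\dotsc,g_d$ satisfy \eqref{triangular}. By Proposition \ref{moving} there are scalars $c_i$ for which
\[
f' - \sum_i c_i g_i = f + \Bigl(m' - \sum_i c_i w_i\Bigr)\phi
\]
is surjective.
\end{proof}

\begin{cor}\label{cyclic}
Let $M$ be as in Theorem \ref{torsion} and let $I$ be a nonzero right ideal. Then $M = mI$ for some $m \in M$. In particular, $M$ is cyclic.
\end{cor}
\begin{proof}
Take $J = I$ and $f = 0$, and let $\phi$ be the inclusion.
\end{proof}

If $A$ satisfies ($\ast$) then its center is an infinite field $k$, and Theorem \ref{torsion} applies to every finitely generated torsion module. For domains we obtain a version of the main theorem of \cite{St3} in which the first generator does not have to be altered.

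\begin{cor}\label{threetotwo}
Let $A$ be a domain satisfying $(\ast)$, and let $a,b,c,d \in A$ with $a$ and $d$ nonzero. There is an $x \in A$ such that
\[
aA + bA + cA = aA + (b+cxd)A.
\]
In particular, $A = dA + xdA$ for some $x \in A$.
\end{cor}
\begin{proof}
Nonzero right ideals of $A$ are essential, so $A/aA$ is torsion. Hence $M = (aA+cA)/aA$ is torsion and the right ideal $J = \{y \in A : by \in aA + cA\}$ is nonzero. Apply Theorem \ref{torsion} with $f(y) = by + aA$ and $\phi(y) = dy$. Writing $m = cx + aA$, we get $aA + (b+cxd)J = aA + cA$. So $aA + (b+cxd)A$ contains $c$, and therefore also $b$. For the last assertion take $(a,b,c) = (d,0,1)$.
\end{proof}

\section{Morita equivalence and numbers of generators}

From now on $A$ satisfies ($\ast$) and all modules are finitely generated. We use the following standard consequences of Goldie's theorem. The function $\rho$ is additive on short exact sequences, and $\rho(M) = 0$ exactly when $M$ is torsion. A nonzero submodule of a projective module has positive reduced rank, and it has reduced rank one exactly when it is uniform. We also note that a nonzero projective module is a generator, because its trace ideal is nonzero and $A$ is simple.

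\begin{prop}\label{onto}
Let $J$ be a submodule of a projective module $P$, and let $f:J \to M$ be a map with $\rho(M) < \rho(J)$. There is a map $g:P \to M$ such that $f + g|_J$ is surjective.
\end{prop}
\begin{proof}
We may assume that $\rho(\coker f)$ is minimal among the maps of the form $f + g|_J$. Let $K = \ker f$, which is nonzero since $\rho(J) > \rho(M)$. As $P$ is projective, there is $\psi:P \to A$ with $\psi(K) \neq 0$. Let $U$ be a uniform right ideal. It is faithful, so $u\psi(K) \neq 0$ for some $u \in U$. Put
\[
\phi = u\psi : P \to U \subset A, \qquad J' = J \cap \ker\phi, \qquad \bar{M} = M/f(J').
\]
Both $\phi(J)$ and $\phi(K)$ have reduced rank one, so $J/(J'+K) \cong \phi(J)/\phi(K)$ is torsion. This module maps onto $f(J)/f(J')$, and hence $\rho(\bar{M}) = \rho(\coker f)$. Since $\phi$ vanishes on $J'$ and $f$ vanishes on $K$, for every $m \in M$ we have
\begin{equation}\label{contains}
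(f+m\phi)(J) \supset f(J') + m\phi(K).
\end{equation}

We claim that $\bar{M}$ is torsion. If not, the quotient of $\bar{M}$ by its torsion submodule is nonzero, and therefore faithful. So there is $m \in M$ such that the image of $m\phi(K)$ in $\bar{M}$ is not torsion. Then \eqref{contains} gives $\rho(\coker(f+m\phi|_J)) < \rho(\bar{M})$, contrary to minimality.

Now Theorem \ref{torsion} applies to $\bar{M}$ and $\phi|_J$. It gives $m \in M$ with $(f+m\phi)(J) + f(J') = M$. By \eqref{contains}, $(f+m\phi)(J) = M$, so we can take $g = m\phi$.
\end{proof}

\begin{lemma}\label{relative}
Let $f:P \to M$ and $a:Q \to M$ be maps with $f(P) + a(Q) = M$. If $P$ is projective and $\rho(M) < \rho(P)$, then $f + ag$ is surjective for some $g:P \to Q$.
\end{lemma}
\begin{proof}
Put $M' = a(Q)$ and $J = f^{-1}(M')$. Then $P/J \cong M/M'$, so $\rho(J) - \rho(M') = \rho(P) - \rho(M) > 0$. By Proposition \ref{onto} there is $g':P \to M'$ with $(f+g')(J) = M'$. Modulo $M'$, the map $f+g'$ agrees with $f$ and so is surjective. Hence $(f+g')(P) = M$. Finally, $g' = ag$ for some $g$ because $P$ is projective.
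\end{proof}

The passage from Lemma \ref{relative} to cancellation in the next proof is the argument of Bass \cite{Ba}.

\begin{thm}\label{projectives}
Let $P$ and $Q$ be projective modules with $0 < \rho(Q) < \rho(P)$.
\begin{enumerate}
\item[(i)] $Q$ is isomorphic to a direct summand of $P$.
\item[(ii)] If $P'$ is projective and $[P'] = [P]$ in $K_0(A)$, then $P' \cong P$.
\end{enumerate}
Moreover, stably free modules of rank at least two are free, and $A$ has stable rank at most two.
\end{thm}
\begin{proof}
(i) Proposition \ref{onto}, with $J = P$ and $f = 0$, gives a surjection $P \to Q$, and this splits.

(ii) We have $P \oplus A^n \cong P' \oplus A^n$ for some $n$. Since $Q$ is a generator, $P \oplus Q^r \cong P' \oplus Q^r$ for some $r$. It therefore suffices to show that $X \oplus Q \cong X' \oplus Q$ implies $X \cong X'$ whenever $X$ is projective and $\rho(X) > \rho(Q)$. Such an isomorphism gives a surjection
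\[
\pi:X \oplus Q \to Q, \qquad \pi(x,q) = f(x) + a(q),
\]
with kernel isomorphic to $X'$. By Lemma \ref{relative}, $f' = f + ag$ is surjective for some $g:X \to Q$. Let $s$ be a section of $f'$, and define automorphisms of $X \oplus Q$ by
\[
\alpha(x,q) = (x,\, q+g(x)), \qquad \beta(x,q) = (x + s(q-a(q)),\, q).
\]
Then $\pi\alpha\beta(x,q) = f'(x) + q$. The kernel of this map is isomorphic to $X$, so $X' \cong X$.

The assertion about stably free modules is (ii) with $Q = A$. Lastly, suppose that $a_1A + \dotsb + a_nA + bA = A$ with $n \geq 2$. Lemma \ref{relative}, with $P = A^n$ and $Q = M = A$, gives $x_1,\dotsc,x_n \in A$ such that $\sum_i (a_i + bx_i)A = A$. This says that the stable rank is at most two.
\end{proof}

Hart and Robson \cite{HR} related Morita equivalence with a domain to the existence of a uniform projective module. We can now produce such a module from a class in $K_0(A)$.

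\begin{thm}\label{morita}
Assume $(\ast)$. Then $A$ is Morita equivalent to a domain if and only if $\rho:K_0(A) \to \Z$ is surjective. This is the case if $A$ has finite right global dimension.
\end{thm}
\begin{proof}
(Only if.) Let $B$ be a domain Morita equivalent to $A$. It is right noetherian, so $B_B$ is uniform. The corresponding $A$ module is uniform and projective, and hence has reduced rank one.

(If.) There are projective modules $P$ and $Q$ with $\rho(P) = \rho(Q) + 1$. Adding $A$ to both, we may assume that $Q \neq 0$. By Theorem \ref{projectives}, $P \cong Q \oplus U$, where $U$ is projective and $\rho(U) = 1$. As $U$ is a generator, $A$ is Morita equivalent to $\End_A(U)$. The image of a nonzero endomorphism of $U$ has reduced rank one, so its kernel has reduced rank zero and vanishes. Thus nonzero endomorphisms of $U$ are injective, and $\End_A(U)$ is a domain.

If $A$ has finite right global dimension, then a uniform right ideal has a finite resolution by finitely generated projective modules. The alternating sum of their reduced ranks is one, so $\rho$ is surjective.
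\end{proof}

\begin{thm}\label{generators}
Assume $(\ast)$. A finitely generated module $M$ is either free, or its minimal number of generators is exactly $\lfloor \rk(M) \rfloor + 1$. In particular, every finitely generated torsion module is cyclic and every right ideal is generated by two elements.
\end{thm}
\begin{proof}
Let $n = \lfloor \rk(M) \rfloor + 1$. Then $\rho(A^n) > \rho(M)$, and Proposition \ref{onto} gives a surjection $A^n \to M$. Suppose that there is also a surjection $A^r \to M$ with $r < n$, so that $r \leq \rk(M)$. Its kernel has reduced rank $r\rho(A) - \rho(M) \leq 0$. Hence the kernel vanishes and $M$ is free. Torsion modules have rank zero and right ideals have rank at most one, which gives the last assertion.
\end{proof}

These bounds are sharp. The first Weyl algebra has a right ideal that is stably free but not principal \cite{We}. So two generators are needed in general, and the strict inequalities of ranks in Proposition \ref{onto} and Theorem \ref{projectives} cannot be relaxed.

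\begin{example}
Let $R$ be a finitely generated commutative $\C$ algebra, $\sigma$ an automorphism of $R$, and $v \in R$. The GWA $T = T(R,\sigma,v)$ is obtained by adjoining $t_+$ and $t_-$ to $R$, with $t_\pm r = \sigma^{\mp 1}(r)t_\pm$, $t_+t_- = v$ and $t_-t_+ = \sigma(v)$. Filter $T$ by placing $R$ in degree zero and $t_\pm$ in degree one. The associated graded ring is a quotient of $R[t_+;\sigma^{-1}][t_-;\sigma]$. Hence $T$ is noetherian of Krull dimension at most $\Kdim R + 2$, by \cite[\S\S 1.6, 6.5]{MR}. So $T$ satisfies ($\ast$) whenever it is simple.

The two generators cannot always be found inside the graded category. Take $R = \C[x_1^{\pm 1},\dotsc,x_n^{\pm 1}]$, $v = 1$ and $\sigma(x_i) = p_ix_i$, where the $p_i$ are distinct prime numbers. A $\sigma$ stable ideal of $R$ is spanned by monomials, so it is $0$ or $R$. As $\sigma$ has infinite order, the skew Laurent ring $T$ is simple \cite[Theorem 1.8.5]{MR}. Let $\lambda$ be a maximal ideal of $R$, and grade $T$ by $\deg t_\pm = \pm 1$. Homogeneous generators of $\lambda T$ can be moved to degree zero by powers of the unit $t_+$, and they then generate $\lambda$ over $R$. Thus $\lambda T$ requires at least $n$ homogeneous generators, while two inhomogeneous ones suffice.
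\end{example}

The finiteness of $\Kdim A$ was used only to ensure that finitely generated torsion modules have finite Krull dimension. Such modules have smaller dimension than $A$ \cite[\S 6.3]{MR}, so our results also hold when $\Kdim A$ is the first infinite ordinal $\omega$. Beyond that, the proof of Theorem \ref{torsion} breaks down because the number of moves is fixed before the induction hypothesis is applied. Over a finite field, the proof of Proposition \ref{moving} breaks down because every scalar might be a root.

\begin{question}
Do Theorems \ref{morita} and \ref{generators} hold for simple noetherian rings whose center is finite, or whose Krull dimension exceeds $\omega$?
\end{question}

\end{document}
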